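\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ge}{\mathcal{G}_\varepsilon}

\begin{document}
\title{Criticality of the ferromagnetic Ashkin-Teller model\\ on iso-radial graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lottini and Rajabpour conjectured that the Ashkin-Teller model on an iso-radial graph is critical when the couplings of each edge are certain explicit functions of its rhombus angle. We prove this for the whole ferromagnetic part of their surface, from the four-state Potts point to the Ising point, on every iso-radial graph with bounded angles. Neither periodicity nor a square-grid property is assumed. The transition is sharp and continuous, and the critical two-point functions depend only on the directions of the tracks between the two points. In particular we obtain the critical lines of the triangular and honeycomb lattices. On these two lattices part of the result extends to negative four-spin coupling.
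\end{abstract}

\section{Introduction}

The Ashkin-Teller model \cite{AT} consists of two Ising models with coupling $\beta$, tied together by a four-spin coupling $\alpha$. On the square lattice it is now well understood. Aoun, Dober and Glazman proved that, for isotropic couplings with $0<\alpha\le\beta$, the transition is sharp and takes place on the self-dual line \cite{ADG}. On that line the model is equivalent to a six-vertex model. Glazman and Lammers proved that the height function of the latter is delocalised, also for anisotropic weights \cite{GL}, and scaling limits have recently been obtained \cite{DKLM,ADHLM,OAI}.

The location of the transition in \cite{ADG} rests on self-duality, which other lattices lack. On iso-radial graphs its natural substitute is the star-triangle relation, as in Baxter's theory of $Z$-invariance \cite{Baxter}. Starting from the integrable weights of \cite{SP}, Lottini and Rajabpour \cite{LR} conjectured that the model is critical on any such graph when
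\begin{equation}\label{surface}
\tanh 2\beta_e=\frac{\sin(\lambda\theta_e/\pi)}{\sin\lambda}\;,\qquad \sinh2\alpha_e=\cos\lambda\,\sinh2\beta_e\;.
\end{equation}
Here $\theta_e$ is the rhombus angle of the edge $e$, and $\lambda$ labels the universality class. They supported the conjecture with simulations of an anisotropic triangular lattice. For the regular triangular and honeycomb lattices the predicted lines go back to \cite{TA}.

As far as we know, beyond the square lattice the conjecture has been proved only at the two ends of the ferromagnetic range $0\le\lambda\le\pi/2$. At $\lambda=\pi/2$ the model splits into two Ising models, which are treated in \cite{CS,LisKW,CIM}. At $\lambda=0$ it is the four-state Potts model. This case is covered by the work of Duminil-Copin, Li and Manolescu on the random-cluster model \cite{DLM}, which follows that of Grimmett and Manolescu on percolation \cite{GM}. These two papers require the graph to be periodic, or to contain a regular grid of tracks (the square-grid property). The removal of such assumptions is raised as a problem in the recent work of Hansen and Manolescu \cite{HM}.

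In this paper we prove the conjecture for all $\lambda\in[0,\pi/2]$, assuming only that the angles stay away from $0$ and $\pi$. If the couplings (\ref{surface}) are multiplied by $t$, correlations decay exponentially for $t<1$ and there is long-range order for $t>1$. At $t=1$ there is neither.

The method is the following. We complete a finite piece of the graph to a tiled polygon with spare tracks in many directions, and we cut a large circle around a vertex $x$ into a bounded number of sets. For each set we find star-triangle moves that touch neither $x$ nor the set, and that create a large piece of rectangular lattice around $x$. The theorem of \cite{GL} then shows that the primal and the dual clusters are small \emph{in one and the same measure}. Small dual clusters force primal circuits, and these imitate plus boundary conditions on the original graph. Completions of finite pieces were used earlier in \cite{dT,CIM,HM}. The new ingredient is the choice of moves adapted to each part of the circle, together with the circuit argument.

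Section \ref{sec:def} defines the model and proves two comparison lemmas. Section \ref{sec:geo} contains the geometry, and Section \ref{sec:main} states and proves the main results. Open questions are collected in the last Section, and the Appendix treats negative $\alpha$.

\section{Ashkin-Teller model: definition and duality}\label{sec:def}

Let $H=(V,E)$ be a finite graph with spins $\sigma_x,\tau_x=\pm1$. An edge $e=xy$ has the weight
\[
\exp\big[\beta_e(\sigma_x\sigma_y+\tau_x\tau_y)+\alpha_e\sigma_x\sigma_y\tau_x\tau_y\big]\;.
\]
In terms of $\rho=\sigma\tau$ this is proportional to
\begin{equation}\label{W}
W_e=\begin{cases}1+a_e\sigma_x\sigma_y&\text{if }\rho_x=\rho_y\;,\\ b_e&\text{if }\rho_x\ne\rho_y\;,\end{cases}
\qquad a_e=\tanh2\beta_e\;,\quad b_e=\frac{e^{-2\alpha_e}}{\cosh2\beta_e}\;.
\end{equation}
Throughout this Section we assume
\begin{equation}\label{range}
0<a_e,\,b_e<1\le a_e+b_e\;,
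\end{equation}
which holds in particular when $\beta_e>0$ and $0\le\alpha_e\le\beta_e$. A superscript $\Gamma\subset V$ means that we condition on $\sigma=\tau=+1$ on $\Gamma$. For non-negative couplings, the Griffiths inequalities \cite{KS68} say that products of spins have non-negative means and covariances. Their means therefore increase with the couplings and with $\Gamma$.

We use a percolation process $\eta$ studied in \cite{GP,Lis,GL}. Given the spins, each edge on which both $\sigma$ and $\tau$ agree is opened independently with probability $2a_e/(1+a_e)$. Given $\rho$, the spins $\sigma$ form an Ising model on the edges where $\rho$ agrees, and $\eta$ is its Fortuin-Kasteleyn (FK) representation. Hence
\begin{equation}\label{ES}
\av{\sigma_x}^\Gamma=P^\Gamma(x\lr\Gamma)\;,\qquad \av{\sigma_x\sigma_y}=P(x\lr y)\;.
\end{equation}
Both spins are constant along an open circuit. So, on a plane graph, if we condition on the outermost open circuit in a region and on its exterior, we see inside it the model with plus boundary conditions, up to global flips of $\sigma$ and $\tau$. We call this the Markov property.

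The first lemma is a variant of the FKG inequalities of \cite{GP,Lis,GL}.

\begin{lemma}\label{mono}
If $\Gamma\subset\Gamma'$, then $\av{\sigma_x}^{\Gamma}\le\av{\sigma_x}^{\Gamma'}$. Moreover $P(x\lr\Gamma')\le2\av{\sigma_x}^{\Gamma'}$.
\end{lemma}

\begin{proof}
Under $P^\Gamma$, the law of the set $S=\{\rho=+1\}\supset\Gamma$ is proportional to
\[
Z(S)\,Z(V\setminus S)\prod_{e\in\partial S}b_e\;.
\]
Here $Z(S)$ is the average of $\prod(1+a_e\sigma_y\sigma_z)$ over uniform $\sigma$ equal to $+1$ on $\Gamma$, the product running over the edges $e=yz$ inside $S$. Adding an edge $yz$ to such a product multiplies its average by $1+a_e\av{\sigma_y\sigma_z}$. By the Griffiths inequalities for the Ising model, this factor is at least $1$ and increases with the set of edges already present. Thus $Z(S\cup S')Z(S\cap S')\ge Z(S)Z(S')$. The other two factors satisfy the same inequality, the last one because $b_e\le1$. So the law of $S$ satisfies the FKG inequality.

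Let $f(S)$ be the magnetisation at $x$ of the Ising model on $S$ with $\sigma=+1$ on $\Gamma'\cap S$, with $f=0$ if $x\notin S$. Let $g(S)$ be the conditional probability that $\sigma=\tau=+1$ on $\Gamma'$. By the Griffiths inequalities both are increasing in $S$. Wiring $\Gamma'\cap S$ can only increase FK connection probabilities, so
\[
P^\Gamma(x\lr\Gamma',\,\rho_x=+1)\le\av{f}^\Gamma\le\frac{\av{fg}^\Gamma}{\av{g}^\Gamma}=\av{f}^{\Gamma'}=\av{\sigma_x}^{\Gamma'}\;.
\]
The left side is at least $P^\Gamma(x\lr\Gamma)$. For $\Gamma=\emptyset$ it equals $\frac12P(x\lr\Gamma')$, by the symmetry $\tau\to-\tau$.
\end{proof}

Now let $H$ be a connected plane graph. The dual model lives on the dual graph $H^*$, with $a$ and $b$ exchanged on each edge. Write $\eta^\circ$ for its percolation process. The following coupling is due to Lis \cite{Lis}.

\begin{lemma}\label{dual}
One can couple $\eta$ and $\eta^\circ$ so that no edge $e$ is closed together with its dual $e^*$.
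\end{lemma}

\begin{proof}
Put spins $\rho$ on $H$ and $\rho^\circ$ on $H^*$. Give the pair $(e,e^*)$ the weight $1$ if both spins agree, $a_e$ if only $\rho^\circ$ disagrees, $b_e$ if only $\rho$ disagrees, and $0$ if both disagree. Let $U_e$ be independent and uniform on $[0,1]$. Open $e$ if $\rho$ agrees and either $\rho^\circ$ disagrees or $U_e\le a_e$. Open $e^*$ if $\rho^\circ$ agrees and either $\rho$ disagrees or $U_e\ge1-b_e$. Since $a_e+b_e\ge1$, one of the two is open.

It remains to identify the marginals. An open edge $e$ has weight $a_e$, whatever $\rho^\circ$ is. A closed edge forces $\rho^\circ$ to agree, and has weight $1-a_e$ if $\rho$ agrees and $b_e$ otherwise. By Euler's formula, the sum over $\rho^\circ$ gives a constant times $2^{k(\eta)+|\eta|}$, where $k$ counts clusters. The same law of $(\rho,\eta)$ comes from (\ref{W}) on writing $1+a\sigma_x\sigma_y=(1-a)+2a\mathbf 1_{\sigma_x=\sigma_y}$ and summing over $\sigma$. The argument for $\eta^\circ$ is symmetric.
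\end{proof}

\section{Rearrangements of iso-radial graphs}\label{sec:geo}

\subsection{Tracks}

Take an edge-to-edge tiling of the plane by rhombi of unit side, and colour its vertices alternately black and white. The black diagonals form an iso-radial graph $G$, and the white ones form its dual $G^*$. The angle $\theta_e$ is the angle of the rhombus of $e$ at the endpoints of $e$. Let $\Ge$ be the class of graphs with all $\theta_e\in[\eps,\pi-\eps]$. It is closed under duality. We write $B(x,n)$ for the open Euclidean disc of centre $x$ and radius $n$.

A \emph{track} is a maximal chain of rhombi glued along parallel sides. A track does not cross itself, and two tracks cross at most once \cite{KSch}. Each track that separates two vertices $y,z$ defines a unit vector, namely its common side oriented from the side of $y$ to the side of $z$. We call these vectors the \emph{steps} from $y$ to $z$. Their sum is $z-y$.

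The median line of a track with step $u$ makes an angle at least $\eps$ with $\pm u$ everywhere. This gives the \emph{cone property}: the side into which $u$ points contains an infinite cone of axis $u$ and half-angle $\eps$, and the other side contains such a cone of axis $-u$.

\begin{lemma}\label{sector}
For $G\in\Ge$, the steps from $y$ to $z$ lie in a sector of angle $\pi-\eps$.
\end{lemma}

\begin{proof}
First consider two steps $u,u'$. If their tracks cross, the angle between them is an angle of a rhombus. If not, the $z$-side of one track is disjoint from the $y$-side of the other, and the cone property bounds the angle by $\pi-2\eps$.

It remains to see that all the steps lie in an open half-plane, which is well known (see \cite[Section 6.3]{BdT}). Otherwise three of them would span the plane positively. Complete a finite piece containing $y$ and $z$ to a tiled convex polygon \cite[Section 4.1]{dT}, in which non-parallel tracks cross, and contract all tracks but these three. The result is a tiled hexagon, and $y$ and $z$ become the interior vertices of its two different tilings. This is impossible.
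\end{proof}

\subsection{Flips with prescribed vertices}

Let $v_1,\dots,v_m$ be pairwise non-parallel unit vectors, and let $T$ be a rhombic tiling of the zonogon $\sum_i[0,1]v_i$. It has one track for each $i$. Each vertex has the form $\sum_{i\in Y}v_i$, and we identify it with its label $Y\subset\{1,\dots,m\}$. For any two labels, the steps from $Y$ to $Y'$ are the $v_i$ with $i\in Y'\setminus Y$ and the $-v_i$ with $i\in Y\setminus Y'$. The labels are \emph{compatible} if these steps lie in an open half-plane; this is the strong separation of \cite{LZ}. A \emph{flip} exchanges the two tilings of a hexagon made of three rhombi. It removes one vertex and creates another.

We use the following standard facts \cite{El,LZ,HS}.
\begin{itemize}
\item[(Z1)] Any two vertices of $T$ are compatible, and are joined by a path whose steps are exactly the steps between them. If four vertices differ only in the indices $i,j$, they are the corners of a tile.
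\item[(Z2)] Draw $v_f$ pointing upwards. Contracting the track $f$ gives a tiling $T\setminus f$ of a smaller zonogon. In it the track becomes an \emph{$f$-path}, that is, a path from the leftmost to the rightmost vertex that always moves to the right. Conversely, any $f$-path can be opened into a track. A vertex $Y$ of $T\setminus f$ gives the vertex $Y$ of $T$ if it is weakly below the path, and the vertex $Y\cup\{f\}$ if it is weakly above.
\item[(Z3)] The pointwise maximum and minimum of two $f$-paths are $f$-paths. An $f$-path can be moved monotonically to any higher one, across one rhombus at a time. Each such move is a flip of $T$.
\end{itemize}

\begin{lemma}\label{track}
Let $T_0$ be a tiling with all the generators except $v_f$. Let $K$ be a family of pairwise compatible labels such that $Y\setminus\{f\}$ is a vertex of $T_0$ for each $Y\in K$. Then there is a tiling $T'$ with $T'\setminus f=T_0$ that has all members of $K$ as vertices. Any $T$ with $T\setminus f=T_0$ can be turned into $T'$ by flips that remove no member of $K$ present in $T$.
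\end{lemma}

\begin{proof}
Take $Y$ and $Y'\cup\{f\}$ in $K$, with $f\notin Y,Y'$. We claim that some $f$-path $\ell_{Y,Y'}$ passes weakly above $Y$ and weakly below $Y'$.

Take any $f$-path through $Y'$. If it passes weakly above $Y$, we are done. Otherwise, opening it gives a tiling that has $Y\cup\{f\}$ and $Y'$ as vertices. By (Z1), the steps from $Y$ to $Y'$ then lie in an open half-plane together with $-v_f$. By hypothesis they also lie in one together with $v_f$. If one step pointed left and another right, a positive combination of the two would equal $v_f$ or $-v_f$, a contradiction. So they all point to the same side, and by (Z1) some $f$-path passes through both $Y$ and $Y'$. This proves the claim.

The path $\ell'=\max_Y\min_{Y'}\ell_{Y,Y'}$ is weakly above every $Y$ and weakly below every $Y'$, and opening it gives $T'$. (If $K$ has labels of only one kind, take the upper or the lower boundary.) Let $\ell$ be the path of $T$. Move it down to $\min(\ell,\ell')$ and then up to $\ell'$. A vertex that is weakly on the same side of $\ell$ and $\ell'$ stays on that side throughout.
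\end{proof}

Now let $G\in\Ge$, let $D$ be the set of rhombi that meet a disc, and let $o$ be a vertex of $D$. Let $\mathcal V$ be a finite list of unit vectors and let $0<\kappa<\eps/4$. Take one generator for each track that separates two vertices of $D$, namely its step away from $o$. Add one \emph{spare} generator for each entry of $\mathcal V$. Rotate all the generators by at most $\kappa$, so that no two are parallel. Label each vertex of $D$ by the set of tracks that separate it from $o$. A \emph{$\kappa$-completion} of $D$ is a tiling of the resulting zonogon that has all these labels as vertices.

\begin{lemma}\label{completion}
A $\kappa$-completion exists, and it contains a slightly deformed copy of $D$.
\end{lemma}

\begin{proof}
The labels are pairwise compatible by Lemma \ref{sector}, and they remain so when indices are forgotten. Start with two generators and insert the others one at a time by Lemma \ref{track}. The second assertion follows from (Z1).
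\end{proof}

Distances between vertices of $D$ will always be measured in $G$. A completion $T$ is coloured as $D$ is, and its black diagonals form a connected plane graph $H_T$. The dual $H_T^*$ consists of the white diagonals, with the white boundary vertices merged into one.

\section{Ashkin-Teller model on iso-radial graphs}\label{sec:main}

\subsection{The critical surface}

In the variables (\ref{W}) the surface (\ref{surface}) reads
\begin{equation}\label{ab}
a_e=a(\theta_e)\;,\quad b_e=a(\pi-\theta_e)\;,\qquad a(\theta)=\frac{\sin(\lambda\theta/\pi)}{\sin\lambda}\;,
\end{equation}
with $a(\theta)=\theta/\pi$ for $\lambda=0$. So the dual model is the model (\ref{ab}) on $G^*$. For $0\le\lambda\le\pi/2$ we have $0\le\alpha_e\le\beta_e$.

Let $m_G(x,n)$ be the mean of $\sigma_x$ when $\sigma=\tau=+1$ outside $B(x,n)$. The plus and free states on $G$ exist by the Griffiths inequalities. Let $L_+$ and $L_-$ be the sets of vertices within distance $2$ of two opposite half-lines issued from a vertex.

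\begin{theorem}\label{main}
Let $\lambda\in[0,\pi/2]$ and $G\in\Ge$. Give the edge $e$ the couplings $(t\beta_e,t\alpha_e)$, where $t>0$ and $(\beta_e,\alpha_e)$ is given by (\ref{surface}).
\begin{itemize}
\item[(i)] If $t<1$, then $m_G(x,n)\le Ce^{-cn}$.
\item[(ii)] If $t=1$, then $m_G(x,n)\to0$ as $n\to\infty$, uniformly in $G$ and $x$. The plus and free states coincide, and
\begin{equation}\label{div}
\sum_{y\in L_+,\;z\in L_-}\av{\sigma_y\sigma_z}=\infty\;.
\end{equation}
In particular $\av{\sigma_y\sigma_z}$ is not $O(|y-z|^{-\gamma})$ for any $\gamma>2$.
\item[(iii)] If $t>1$, then $m_G(x,n)\ge c$ for all $n$.
\end{itemize}
The constants $c,C>0$ depend only on $\eps$, $\lambda$ and $t$.
\end{theorem}

We shall see in Section \ref{sec:sharp} that the same bounds hold for the mean of $\sigma_x\tau_x$, and that (i) and (iii) pass to the two-point functions.

On the regular triangular lattice $\theta=\pi/3$, and (\ref{ab}) gives $b^2=a(1+a)$. On the honeycomb lattice it gives $a^2=b(1+b)$. In terms of the couplings these lines are, respectively,
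\begin{equation}\label{lines}
e^{4\alpha}(e^{4\beta}-1)=2\;,\qquad e^{4\alpha}\sinh^22\beta-e^{2\alpha}\cosh2\beta=1\;.
\end{equation}
As $\lambda$ goes from $0$ to $\pi/2$, the ratio $\alpha/\beta$ goes continuously from $1$ to $0$. So Theorem \ref{main} gives the phase diagram of both lattices in the whole sector $0\le\alpha\le\beta$: there is a single transition, and it lies on (\ref{lines}).

We shall use the star-triangle relation \cite{SP}, which is quickly checked in the variables (\ref{W}). Take a triangle whose edge $jk$ has angle $\theta_i$ and parameters $(a_i,b_i)$, where $\{i,j,k\}=\{1,2,3\}$ and $\theta_1+\theta_2+\theta_3=\pi$. A flip turns it into a star whose edge $0i$ has parameters $(b_i,a_i)$. The formula $\sin(\lambda-x)\sin(\lambda-y)-\sin x\sin y=\sin\lambda\sin(\lambda-x-y)$ gives $b_jb_k=a_i+a_ja_k$. Summing over the spins at $0$, we find
\begin{align*}
2\Big(1+a_1a_2a_3+\sum_ib_jb_k\sigma_j\sigma_k\Big)&=2\prod_i(1+a_i\sigma_j\sigma_k)&&\text{if }\rho_1=\rho_2=\rho_3\;,\\
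2a_1(1+b_2b_3\sigma_2\sigma_3)+2a_2a_3&=2b_2b_3(1+a_1\sigma_2\sigma_3)&&\text{if }\rho_1\ne\rho_2=\rho_3\;.
\end{align*}
In both cases this is twice the weight of the triangle. Therefore \emph{at $t=1$ a flip preserves the joint law of the spins at the vertices it does not remove}.

\subsection{Magnetisation on the surface}\label{sec:mag}

In this Subsection $t=1$. Let $Q_N(\theta)$ be a $2N\times2N$ array of translates of one rhombus of angle $\theta$, with a black centre. It is a piece of a rectangular lattice and has $4N$ tracks. Let $\mu_N(\theta)$ be the mean of $\sigma$ at the centre, with plus boundary conditions.

Our one input about the square lattice is the theorem of Glazman and Lammers \cite{GL}: \emph{in the six-vertex model with weights $0<a,b\le c\le a+b$ and flat boundary conditions, the variance of the height at a fixed face is unbounded as the domain grows.} By monotonicity in the boundary values, it does not matter which bounded boundary values are used.

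\begin{lemma}\label{rect}
If the weights of $Q_N(\theta)$ satisfy (\ref{range}), then $\mu_N(\theta)$ decreases to $0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Monotonicity follows from Lemma \ref{mono}. Take a finite domain of the rectangular lattice around $x$, merge the fixed vertices into one vertex $\partial$, and use the construction of Lemma \ref{dual}. The pair $(\rho,\rho^\circ)$ encodes the residue modulo $4$ of a height function $h$. This function is even on black vertices, changes by $\pm1$ along each side of a rhombus, and vanishes at $\partial$. Its weight is
\[
\prod_e b_e^{|\nabla_eh|/2}\,a_e^{|\nabla_{e^*}h|/2}\;,
\]
which is that of the six-vertex model with weights $a(\theta)$, $a(\pi-\theta)$ and $c=1$.

Let $\nu$ be the law of $h(x)$. The height is constant along open edges, so $\nu(0)\ge\av{\sigma_x}^{\partial}$. The weight is log-supermodular in $h$, since $a_e,b_e\le1$. Apply the four-functions theorem \cite{AD} to the sets $\{h(\partial)=0,\,h(x)=j+2\}$ and $\{h(\partial)=2,\,h(x)=j\}$. It gives $\nu(j+2)\nu(j-2)\le\nu(j)^2$, so $\nu$ is a symmetric log-concave law on $2\mathbb Z$.

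If $\mu_N(\theta)\ge m>0$ for all $N$, then by Lemma \ref{mono} we have $\nu(0)\ge m$ in every domain. Log-concavity then bounds the variance of $\nu$ in terms of $m$, contrary to \cite{GL}.
\end{proof}

The next statement is the core of the proof.

\begin{proposition}\label{arm}
For each $\delta>0$ there are $r$, $\kappa$ and a finite list $\mathcal V$, depending only on $\eps,\lambda,\delta$, with the following property. Let $G\in\Ge$, let $x$ be a black vertex, and let $D$ contain the rhombi that meet $B(x,r+2)$. Let $T$ be any $\kappa$-completion of $D$ whose spare directions include $\mathcal V$. Then, in the model on $H_T$, the probability that $x$ is connected in $\eta$ to distance $r$ is at most $\delta$. The same holds for a white vertex and $\eta^\circ$.
\end{proposition}

\begin{proof}
\emph{Choice of constants.} Cut the unit circle into $J=\lceil8\pi/\eps\rceil$ equal arcs $I_1,\dots,I_J$, with midpoints $d_1,\dots,d_J$. By Lemma \ref{rect} and Dini's theorem, there is $N$ such that $\mu_N(\theta)\le\delta/(4J^2)$ for all $\theta\in[\eps/4,\pi-\eps/4]$. Choose $\kappa\le\eps/100$ so small that this magnetisation stays below $\delta/(2J^2)$ when the direction of each track of $Q_N(\theta)$ is rotated by at most $2\kappa$.

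Let $\Xi$ be a finite set of unit vectors that comes within an angle $\kappa$ of every direction. Put $M=N|\Xi|+1$ and $r=JM$. The list $\mathcal V$ consists of $N$ copies of $-\xi$ for each $\xi\in\Xi$, and $N$ copies of each of $\pm d_j^\perp$, where $\perp$ denotes rotation by $\pi/2$.

\emph{Cutting the circle.} Let $\Gamma_{jk}$ be the set of black vertices $z$ with $r\le|z-x|<r+2$ such that, in $G$,
\begin{itemize}
\item all the steps from $x$ to $z$ make an angle at most $\pi/2-3\eps/8$ with $d_j$;
\item at least $M$ of these steps lie in $I_k$.
\end{itemize}
Every black vertex in this ring belongs to some $\Gamma_{jk}$. Indeed, Lemma \ref{sector} provides $j$, and $k$ exists because there are at least $JM$ steps. Edges are shorter than $2$, so by Lemma \ref{mono} the probability to be estimated is at most $2\sum_{j,k}\av{\sigma_x}^{\Gamma_{jk}}$. It is enough to prove, for each non-empty $\Gamma=\Gamma_{jk}$, that
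\begin{equation}\label{goal}
\av{\sigma_x}^{\Gamma}\le\frac{\delta}{2J^2}\;.
\end{equation}

\emph{Four families of tracks.} Consider the tracks of $G$ whose step away from $x$ lies in $I_k$. Two of them cannot cross, since their steps differ by less than $\eps$. Their far sides intersect, by the cone property, so these tracks are nested. Hence the $M$ of them nearest to $x$ separate $x$ from \emph{every} vertex of $\Gamma$. Among these $M$ tracks, choose a family $F_1$ of $N$ tracks whose steps are within $\kappa$ of a single $\xi\in\Xi$.

Write $d=d_j$. Let $F_2$, $F_3$, $F_4$ be the families of $N$ spare tracks with directions $d^\perp$, $-\xi$, $-d^\perp$. The angle $\theta$ between $\xi$ and $d^\perp$ lies in $[\eps/4,\pi-\eps/4]$. Order each family in any way. Let $Q$ be the set of labels obtained from $x$ by crossing the first $p$ tracks of $F_i$ and the first $p'$ tracks of $F_{i+1}$, where $0\le p,p'\le N$ and $i$ is taken modulo $4$. These labels are the vertices of a deformed copy of $Q_N(\theta)$ centred at $x$, though they need not be vertices of $T$. Since $M>N$, the sets $Q$ and $\Gamma$ are disjoint.

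\emph{Compatibility.} We check that the labels in $Q\cup\Gamma$ are pairwise compatible. For two members of $\Gamma$ this is (Z1). Between two members of $Q$, each step is close to one fixed choice of $\pm\xi$ or to one fixed choice of $\pm d^\perp$, so the steps lie in an open half-plane.

Finally take $y\in Q$ and $z\in\Gamma$. All of $F_1$ separates $x$ from $z$, and no spare track does. So the steps from $y$ to $z$ are of three kinds: steps from $x$ to $z$, reversed steps of $F_3$, and reversed steps of at most one of $F_2,F_4$. Those of the first two kinds are within $\pi/2-\eps/4$ of $d$. Those of the third are within $\kappa$ of one of $\pm d^\perp$. Together they span an angle of at most $\pi-\eps/4+\kappa<\pi$.

\emph{Flips.} Start with $K=\Gamma\cup\{x\}$, and treat the $4N$ tracks one at a time, each family in its order. When treating the track $f$, add to $K$ the members of $Q$ that differ from $x$ only by $f$ and by tracks already treated. Each new label differs from an old one only by $f$. So Lemma \ref{track} gives flips that create the new labels and remove no old one.

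At the end we have a tiling $T'$ that contains $Q$ and, by (Z1), its rhombi. No flip has removed $x$ or a vertex of $\Gamma$, so $\av{\sigma_x}^\Gamma$ is the same in $T$ and $T'$. By Lemma \ref{mono}, it can only increase if we fix all the spins of $T'$ that are not interior to $Q$. This proves (\ref{goal}).

For a white vertex the proof is the same on $H_T^*$. The merged vertex is never removed by a flip and is not interior to $Q$.
\end{proof}

Proposition \ref{arm} concerns the boundary conditions created by a completion. We now pass to plus boundary conditions.

\begin{proposition}\label{zero}
At $t=1$, $\sup_{G\in\Ge}\sup_x m_G(x,n)\to0$ as $n\to\infty$.
\end{proposition}

\begin{proof}
Fix $\delta\in(0,\frac12)$ and let $k=r(\delta)$ be the radius of Proposition \ref{arm}. At most $Ck^2$ faces of $G$ meet $B(x,k)$, with $C=C(\eps)$. Put $\delta'=\delta/(Ck^2)$, $r'=r(\delta')$ and $n=k+r'+3$. Note that $n$ depends neither on $G$ nor on $x$.

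Let $T$ be a completion of the rhombi that meet $B(x,n+2)$, with the spare directions required for both $\delta$ and $\delta'$. Take $\kappa$ small enough for both, and so small that the deformation changes $m_G(x,n)$ by less than $\delta$. Couple $\eta$ and $\eta^\circ$ on $H_T$ and $H_T^*$ by Lemma \ref{dual}.

With probability at least $1-\delta$, no face meeting $B(x,k)$ is connected in $\eta^\circ$ to distance $r'$. On this event, the exterior boundary of the union of the $\eta^\circ$-clusters of these faces is open in $\eta$. It is a circuit in $B(x,n)$ that surrounds $B(x,k)$.

Condition on the outermost such circuit. By the Markov property, (\ref{ES}) and Lemma \ref{mono}, the vertex $x$ is connected to it with probability at least $m_G(x,n)-\delta$. In that case $x$ is connected to distance $k$, which has probability at most $\delta$. Hence
\[
(1-\delta)\big(m_G(x,n)-\delta\big)\le\delta\;,
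\]
and $m_G(x,n)\le3\delta$. Since $m_G(x,n)$ decreases with $n$, the proof is complete.
\end{proof}

\subsection{Away from the surface}\label{sec:sharp}

We now prove parts (i) and (iii) of Theorem \ref{main}. As in \cite{ADG}, we apply the method of \cite{DRT} to the random-cluster representation of \cite{CM,PV}. The uniformity in Proposition \ref{zero} takes the place of translation invariance.

The weight of an edge is proportional to $1+w_1(\mathbf 1_\sigma+\mathbf 1_\tau)+w_2\mathbf 1_\sigma\mathbf 1_\tau$, where the indicators denote agreement and
\[
w_1=e^{2\beta-2\alpha}-1\;,\qquad w_2=e^{4\beta}-1-2w_1\;.
\]
Expanding gives a measure $\phi$ on pairs of edge sets $(\omega,\omega')$. Its weight is $2^{k(\omega)+k(\omega')}$, times $w_1$ for each edge in exactly one of the two sets and $w_2$ for each edge in both. For $0\le\alpha\le\beta$ we have $w_1\ge0$ and $w_2\ge w_1^2$. So $\phi$ satisfies the FKG lattice condition and increases with the boundary conditions \cite{PV}.

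The spins $\sigma$ and $\tau$ are independent signs on the clusters of $\omega$ and $\omega'$. In particular $m_G(x,n)$ is the wired probability that $x$ is connected to the boundary in $\omega$. Together with the Griffiths inequalities this gives, for plus boundary conditions,
\[
\av{\sigma_x}^2\le\av{\sigma_x\tau_x}\le\av{\sigma_x}\;,
\]
and, in the plus state, $\av{\sigma_x}\av{\sigma_y}\le\av{\sigma_x\sigma_y}\le m_G(x,|x-y|)$. These are the comparisons announced after Theorem \ref{main}.

\emph{A self-dual family.} Let $\phi_s$ be obtained from the measure at $t=1$ by the change $(w_1,w_2)\to(sw_1,s^2w_2)$. It also satisfies the lattice condition. By Euler's formula, planar duality acts as $(w_1,w_2)\to(2w_1/w_2,4/w_2)$. At $t=1$ we have
\[
w_1=\frac{a+b-1}{1-a}\;,\qquad w_2=\frac{2(1-b)}{1-a}\;,
\]
and this map exchanges $a$ and $b$. So the dual of $\phi_s$ on $G$ is $\phi_{1/s}$ on $G^*$.

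By the FKG inequality, the measure increases stochastically when $w_1$ and $w_2/w_1$ both increase. For $\lambda>0$ and couplings $(t\beta,t\alpha)$, these two quantities are
\[
e^{2t(\beta-\alpha)}-1\qquad\text{and}\qquad\frac{e^{4t\beta}-1}{e^{2t(\beta-\alpha)}-1}-2\;.
\]
Both increase strictly with $t$, the second because $xe^x/(e^x-1)$ is increasing. For $\lambda=0$ we have $w_1=0$, and only $w_2=e^{4t\beta}-1$ matters. Since the angles lie in a compact interval, the measure at $t<1$ is dominated by some $\phi_s$ with $s<1$, and the measure at $t>1$ dominates some $\phi_s$ with $s>1$. We may take $s\in[\frac12,2]$.

\emph{Exponential decay.} Let $A$ be the event that $x$ is connected in $\omega$ to distance $n$, and consider $\phi_s$ wired outside $B(x,2n)$. Put
\[
p_n(s)=\sup_{G\in\Ge}\sup_x\phi_s(A)\;,\qquad p_0=1\;,\qquad\Sigma_n(s)=\sum_{j<n}p_j(s)\;.
\]
Proposition \ref{zero} and the comparison of boundary conditions give $p_n(1)\to0$.

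The marginal law of $\omega$ is strictly positive and inherits the lattice condition. For such a measure, \cite[Theorem 1.1]{DRT} states that
\[
\mathrm{Var}(\mathbf 1_A)\le\sum_e\delta_e\,\mathrm{Cov}(\mathbf 1_A,\omega_e)
\]
for any algorithm that determines the increasing event $A$, where $\delta_e$ is the probability that it queries $e$. For $1\le k\le n$, use the algorithm that explores, along edges with an endpoint in $B(x,n)$, the clusters of the ring $k\le|y-x|<k+2$. It queries an edge only if an endpoint is connected to the ring. For a vertex at distance $j$ from the ring this has probability at most $p_{\lfloor j/8\rfloor}(s)$, by comparison of boundary conditions. So the average of $\delta_e$ over $k$ is at most $C\Sigma_n(s)/n$.

Moreover $s\frac{d}{ds}\phi_s(A)=\sum_e\mathrm{Cov}(\mathbf 1_A,\omega_e+\omega'_e)$, and all these covariances are non-negative. Also $1-\phi_s(A)\ge c$, as one sees by closing the edges at $x$. Hence $\frac{d}{ds}\log\phi_s(A)\ge cn/\Sigma_n(s)$ for $\frac14\le s\le1$. Integrating and taking the supremum, we obtain for $\frac14\le s_0<s_1\le1$
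\begin{equation}\label{int}
p_n(s_0)\le p_n(s_1)\exp\Big(-cn\int_{s_0}^{s_1}\frac{ds}{\Sigma_n(s)}\Big)\;.
\end{equation}
In particular, the increasing function $p_n$ satisfies $p_n'\ge cnp_n/\Sigma_n$ almost everywhere. Since $p_i/\Sigma_i\ge\log(\Sigma_{i+1}/\Sigma_i)$, it follows that
\[
\sum_{i=1}^n\frac{p_i(1)}{i}\ \ge\ c\int_{s_0}^1\sum_{i=1}^n\frac{p_i(s)}{\Sigma_i(s)}\,ds\ \ge\ c(1-s_0)\log\Sigma_{n+1}(s_0)\;.
\]
The left side is $o(\log n)$, so $\Sigma_n(s)=n^{o(1)}$ for every $s<1$. Then (\ref{int}) shows that $p_n(s)$ is summable for every $s<1$, so $\Sigma_n(s)$ is bounded. A second use of (\ref{int}) gives $p_n(s)\le e^{-c(s)n}$. This proves (i).

\emph{Long-range order.} For $s>1$, duality bounds the probability that a white vertex is connected to distance $j$ in the dual of $\omega$ by $p_j(1/s)$. The probability that a dual circuit surrounds $B(x,k)$ is therefore at most $C\sum_{j\ge k}j\,p_j(1/s)$. This is less than $\frac12$ for some fixed $k$. So, with probability at least $\frac12$, a vertex of $B(x,k+2)$ is connected to the wired boundary. By the FKG inequality, we can also open all the edges that meet $B(x,k+4)$ at a bounded cost. This proves (iii).

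\subsection{Correlations on the surface}\label{sec:corr}

We return to $t=1$ and finish the proof of (ii). Consider the free model on the part of $G$ enclosed by a large circuit. By Lemma \ref{mono}, applied to the dual model, a white vertex $y$ far from this circuit is connected in $\eta^\circ$ to distance $r$ with probability at most $2m_{G^*}(y,r)$. Now argue as in the proof of Proposition \ref{zero}. For all $k$ and $\delta$ there is $n$ such that, in every large enough domain,
\begin{equation}\label{circ}
P\big(\text{an open circuit in }B(x,n)\text{ surrounds }B(x,k)\big)\ge1-\delta\;.
\end{equation}

Take for $x$ the common origin of the two half-lines. A circuit as in (\ref{circ}) meets both $L_+$ and $L_-$. By (\ref{ES}), the part of the sum (\ref{div}) with $y,z\in B(x,n)\setminus B(x,k)$ is then at least $1-\delta$. As $k$ is arbitrary, the sum diverges.

Next let $X$ be a product of spins in $B(x,k)$. If $X$ is even in both $\sigma$ and $\tau$, then (\ref{circ}), the Markov property and the Griffiths inequalities give
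\[
\av X^{+}-2\delta\le\av X^{\rm free}\le\av X^+\;.
\]
Otherwise $\av X^{\rm free}=0$ by symmetry. Also $\av X^+=0$, because $X$ has conditional mean zero unless one of its vertices is connected to the boundary in $\omega$ or $\omega'$. So the two states coincide, and Theorem \ref{main} is proved. \qed

\medskip
The same tools establish Baxter's $Z$-invariance \cite{Baxter} for the two-point functions. A related statement for the random-cluster model appears in \cite{HM}.

\begin{theorem}\label{Zinv}
Let $\lambda\in[0,\pi/2]$ and $t=1$. On iso-radial graphs with bounded angles, $\av{\sigma_x\sigma_y}$ and $\av{\sigma_x\tau_x\sigma_y\tau_y}$ depend only on $\lambda$ and on the unordered list of steps from $x$ to $y$.
\end{theorem}

\begin{proof}
Let $u_1,\dots,u_p$ be the steps in any order, and let $d$ bisect the sector they span. Take the path with steps $\dots,d,d,u_1,\dots,u_p,d,d,\dots$ and all its translates by multiples of $d^\perp$. By Lemma \ref{sector} they define a graph $G'\in\mathcal G_{\eps/2}$, which depends only on the list.

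Complete a large disc of $G$ around $x$ and $y$, with $N$ spare tracks in each of the directions $\pm d,\pm d^\perp$. These tracks, together with the $p$ tracks between $x$ and $y$, define the labels of a deformed piece of $G'$. The labels are pairwise compatible. Start from $K=\{x,y\}$ and apply Lemma \ref{track}, first to the tracks along the path and then to those of the translates. This creates the piece by flips that keep $x$ and $y$.

By the Griffiths inequalities, the correlation in the completion lies between the free and plus values for the deformed disc of $G$. It also lies between those for the deformed piece of $G'$. Let $\kappa\to0$, then let the disc and $N$ grow, and apply Theorem \ref{main}(ii) to $G$ and $G'$.
\end{proof}

For example, the critical correlations along a lattice line of the triangular lattice are exactly those along a row of the rectangular lattice whose row edges have $\theta=\pi/3$.

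\subsection{A consequence for the random-cluster model}

The argument of Section \ref{sec:mag} applies also to the random-cluster model with $1\le q\le4$ and the iso-radial weights of \cite{DLM}. Take for $\eta$ the configuration and for $\eta^\circ$ its planar dual, so that Lemma \ref{dual} is immediate. Let $m_G$ and $\mu_N$ be the wired probabilities of connection to the boundary. Lemma \ref{rect} is then contained in \cite[Theorem 1.1]{DLM}. In Proposition \ref{arm}, replace $\av{\sigma_x}^\Gamma$ by $P(x\lr\Gamma)$, which flips preserve by \cite[Section 2]{DLM}. The comparison of boundary conditions replaces Lemma \ref{mono}.

With these substitutions the proofs of Propositions \ref{arm} and \ref{zero} are unchanged. Thus on every $G\in\Ge$ the wired measure has no infinite cluster, and so it equals the free measure. For bounded angles, this confirms the uniqueness that Hansen and Manolescu expect on non-periodic graphs \cite[Section 2.4]{HM}.

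\section{Conclusions}

We have proved that the surface proposed in \cite{LR} carries a sharp and continuous transition whenever its couplings are ferromagnetic, on every iso-radial graph with bounded angles. Integrability entered only through the star-triangle relation.

Several questions remain. The conjecture of \cite{LR} also covers $\lambda>\pi/2$, where $\alpha<0$, and there we have only the partial result of the Appendix. The obstacle is that a completion contains thin rhombi, whose weights then violate (\ref{range}). We do not compute critical exponents, and we do not locate the non-integrable part of the anisotropic critical manifold. It would also be interesting to remove the bound on the angles, and to carry the square-lattice scaling limits over to general iso-radial graphs.

\appendix
\section{Triangular and honeycomb lattices beyond the Ising point}

Let $G$ be a triangular or honeycomb lattice, possibly anisotropic, built from three kinds of rhombi. Let $\pi/2<\lambda<\pi$, and assume that the weights (\ref{ab}) satisfy $a_e,b_e<1$ on every edge. The rest of (\ref{range}) is automatic. For the regular lattices the assumption means $\lambda<3\pi/5$. On the honeycomb lattice this is the entire range in which the couplings are real and finite \cite{LR}.

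\begin{proposition}
Under these assumptions $m_G(x,n)\to0$, and (\ref{div}) holds in every limit of free states on domains enclosed by circuits.
\end{proposition}

\begin{proof}
Here the flips can be made inside $G$, so that no new angle appears. Combinatorially we are dealing with lozenge tilings of a triangular grid, whose edges we orient along three unit vectors with sum zero.

A tiling is encoded by Thurston's height function \cite{Th}. It increases by $1$ along an oriented edge that is a side of a lozenge, and decreases by $2$ along any other. We fix its residues modulo $3$ once and for all. Maxima and minima of height functions are height functions. Two height functions that differ at finitely many vertices are joined by flips made only at those vertices.

Let $h$ be the height function of $G$, which is bounded. Let $g$ be that of the tiling by a single kind of rhombus, of angle $\theta$, with $g(x)=h(x)$. Let $Q$ be the vertex set of the copy of $Q_N(\theta)$ centred at $x$. With $\mathrm{dist}$ the length of a shortest oriented path, put
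\[
g^+(z)=\min_{y\in Q}\big(g(y)+\mathrm{dist}(y,z)\big)\;,\qquad g^-(z)=\max_{y\in Q}\big(g(y)-\mathrm{dist}(z,y)\big)\;.
\]
These are height functions. They equal $g$ on $Q$, and they tend to $+\infty$ and $-\infty$ at infinity. So $\max(g^-,\min(h,g^+))$ equals $g$ on $Q$, and it equals $h$ at $x$ and outside a bounded set.

Finitely many flips that keep $x$ therefore create $Q_N(\theta)$ around $x$. The star-triangle relation and Lemma \ref{mono} give $m_G(x,n)\le\mu_N(\theta)$ for large $n$, and this tends to $0$ by Lemma \ref{rect}. The same holds for $G^*$. The derivation of (\ref{div}) in Section \ref{sec:corr} used only this fact and (\ref{range}), so it applies here as well.
\end{proof}

We make no claim about the behaviour away from the surface in this range.

\end{document}
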